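\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ed}{\mathrm{ed}}
\newcommand{\conn}{\mathrm{conn}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Est}{\mathrm{Est}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SAMPLE}{\textsc{Sample}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{A triply logarithmic approximation to edit distance in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that takes two strings of length at most $n$, runs in time $O(n)$, and with high probability approximates their edit distance within a factor $O(\log\log\log n)$. The best factor previously known in time $n\,\mathrm{polylog}\,n$ was $n^{1/3+o(1)}$. On distances above $\sqrt n$ the algorithm is sublinear: it achieves factor $O(\log\log\log n)$ in time $n^{1-1/\log\log n}$, and factor $O(\log\log n)$ in time $n^{1-\delta}$ for a constant $\delta>0$.
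\end{abstract}

\section{Introduction}

The \emph{edit distance} $\ed(x,y)$ is the least number of single-symbol insertions, deletions and substitutions that turn $x$ into $y$. Chakraborty, Das, Goldenberg, Kouck\'y and Saks~\cite{CDGKS} approximated it within a constant factor in truly subquadratic time. Kouck\'y and Saks~\cite{KS} asked how fast such an approximation can be. They, and independently Brakensiek and Rubinstein~\cite{BR}, reached time $n^{1+\epsilon}$ on far input pairs. Andoni and Nosatzki~\cite{AN20} extended this to all pairs, and a recent preprint of OpenAI~\cite{OAI} gives a $(1+\epsilon)$-approximation in time $n^{1+o(1)}$.

None of these algorithms is known to run in time $n\,\mathrm{polylog}\,n$. Within that time, the best published factor we know of is still the $n^{1/3+o(1)}$ of Batu, Erg\"un and Sahinalp~\cite{BES}. We show that linear time suffices for a factor that is very nearly constant.

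\begin{theorem}\label{thm:main}
There is a randomized algorithm that takes strings $x,y$ of length at most $n$, runs in time $O(n)$, and outputs a number $U$ such that, with probability at least $1-1/n$,
\[
\ed(x,y)\le U\le O(\log\log\log n)\cdot\ed(x,y).
\]
\end{theorem}

The model is the word RAM with $\Theta(\log n)$-bit words, and symbols are integers bounded by a polynomial in $n$. The result is asymptotic, and its hidden constants are very large. We do not obtain a constant factor in linear time. That problem remains open.

\medskip\noindent{\bf Other prior work.}
Exact computation in truly subquadratic time would refute the Strong Exponential Time Hypothesis~\cite{BI}. A distance $k$ can be computed exactly in time $O(n+k^2)$~\cite{LV,LMS}. Andoni and Onak~\cite{AO} obtained factor $2^{\wt O(\sqrt{\log n})}$ in time $n^{1+o(1)}$. Andoni, Krauthgamer and Onak~\cite{AKO} obtained factor $(\log n)^{O(1/\epsilon)}$ in time $n^{1+\epsilon}$, while sampling only $n^{\epsilon}$ symbols of one string. Mao and Rubinstein~\cite{MR} gave an approximation scheme with running time $n^2/2^{\log^{\Omega(1)}n}$, and Gorbachev~\cite{Gor} obtained factor $3$ in time $\wt O(n^{11/6})$.

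\medskip\noindent{\bf Reduction to a gap algorithm.}
A \emph{gap algorithm} with threshold $k$ and \emph{quality} $Q$ accepts if $\ed(x,y)\le k$ and rejects if $\ed(x,y)>Qk$. Throughout, logarithms are binary, $n$ is sufficiently large, and
\[
L=\lceil\log n\rceil,\qquad \ell=\lceil\log L\rceil .
\]
Distances up to $\sqrt n$ can be computed exactly in linear time, so Theorem~\ref{thm:main} reduces to the following.

\begin{theorem}\label{thm:gap}
There are constants $C,\epsilon_0>0$ with the following property. For every integer $m$ with $2^{CL\log\ell/\ell}\le m\le n^{\epsilon_0}$ and every power of two $k\in[\sqrt n,2n]$, there is a gap algorithm with threshold $k$, quality $O(\ell\log m/L)$, running time $O(n/\sqrt m)$ and error probability at most $n^{-2}$.
\end{theorem}

The smallest allowed $m$ gives quality $O(\log\log\log n)$. The largest gives quality $O(\log\log n)$ in truly sublinear time.

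\subsection{Two speed-up routines}

The first routine (Section~\ref{sec:sample}) reduces the gap problem, at a constant loss in quality, to comparisons that involve only a sparse random set of blocks of $x$. Its overhead is $n^{O(\log\ell/\ell)}$. The second (Section~\ref{sec:batch}) compares all pairs from two lists of $N$ short strings in time $N^{2-\delta}$. It loses an additive constant in quality each time the string length grows by a factor $N^{\Theta(1/\log\log N)}$.

We apply the first routine twice, sampling $x$ at large scales and $y$ at small scales. What remains is a batch of comparisons between blocks of length $m$, and the second routine answers each of them in much less than $m$ time. To pay for the overhead we need $m=n^{O(\log\ell/\ell)}$. The loss is therefore $O(\log\ell)=O(\log\log\log n)$.

The first routine follows the plan of~\cite{OAI}. From that paper we take the refinement of a coarse table in passes, the averaged cost proxies, the narrow band around a predicted alignment, the telescoping variance bound, and the use of online learning inside the band. The idea that an alignment is nearly straight at most scales goes back to~\cite{MR}, and the coarse table to~\cite{AKO}. The algorithm of~\cite{OAI} makes more recursive calls at a node than the node has children. Ours must visit only a few children, which requires taking minima of noisy estimates without accumulating bias. The \emph{selectors} of Section~\ref{sec:selectors} do this. We use no result of~\cite{OAI} without proof.

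The second routine uses pivots as in~\cite{BEGHS,CDGKS,KS}, and grouping with fast matrix multiplication as in~\cite{Val,ACW}. Its main step is a least-squares argument for which we know no earlier source. Sampling both strings so that the samples meet was used for the Ulam distance in~\cite{AN10}.

\section{Preliminaries}

{\bf Windows.} When $x$ is compared with $y$, we extend $y$ in both directions by copies of a new symbol. A \emph{window} is a pair of integers $q=(q^-,q^+)$ with $q^-\le q^+$, and $y_q$ is the substring at positions $q^-+1,\dots,q^+$. We write $|q-r|=|q^--r^-|+|q^+-r^+|$. The \emph{connection cost} of windows $q_1,\dots,q_M$ in $q$ is
\[
\conn=|q_1^--q^-|+\sum_{i=1}^{M-1}|q_{i+1}^--q_i^+|+|q^+-q_M^+| .
\]

\begin{proposition}\label{prop:conn}
$\ed(x_1\cdots x_M,y_q)\le\conn+\sum_i\ed(x_i,y_{q_i})$.
\end{proposition}

\begin{proof}
Walk from $q^-$ to $q^+$, crossing $q_1,\dots,q_M$ in order and jumping between them. Let the forward jumps have total length $a$ and the backward jumps total length $b$. The positions of $q$ are first crossed in increasing order, and at most $a$ of them are first crossed in a jump. So $y_q$ and $y_{q_1}\cdots y_{q_M}$ have a common subsequence of length at least $|y_q|-a$. The second string has length $|y_q|-a+b$, so their distance is at most $a+b=\conn$.
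\end{proof}

In particular, $\ed(x,y_q)$ is $1$-Lipschitz in $q$.

\medskip\noindent{\bf Trees and oracles.} Let $M$ be the power of two with $L^{0.01}/2<M\le L^{0.01}$. Suppose $x$ is cut into $M^d\le n$ consecutive, possibly empty blocks, with $d\ge1$. We regard the blocks as the leaves of a complete $M$-ary tree, whose height is $d=O(L/\ell)$. A node $v$ has a substring $x_v$ and children $v_1,\dots,v_M$. The \emph{left and right shifts} of a window $q$ at $v$ are the differences between the endpoints of $q$ and those of $x_v$.

An \emph{oracle of quality $\alpha$} takes a leaf $v$, a window $q$ and a threshold $a$. It accepts if $\ed(x_v,y_q)\le a$ and rejects if $\ed(x_v,y_q)>\alpha a$.

We can now state the two routines.

\begin{theorem}[Sampling]\label{thm:sample}
There are a number $s=2^{O(L\log\ell/\ell)}$ and a randomized algorithm $\SAMPLE$ with the following properties. Let $\alpha\le L$ and $k\in[1/(64\alpha),2n]$ be powers of two. The algorithm accesses $x$ and $y$ only through an oracle of quality $\alpha$, whose answers must be independent of its coins. The coins and $d$ alone determine numbers $Z_v$, one for each node, with $\E Z_v\le s$. These numbers can be computed in time $sM^d$. With probability at least $1-n^{-10}$:
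\begin{enumerate}
\item $\SAMPLE$ accepts if $\ed(x,y)\le k$ and rejects if $\ed(x,y)>32\alpha k$.
\item It takes at most $s\sum_vZ_v$ steps, counting a query as one step.
\item In each query $(v,q,a)$, the threshold $a$ is a power of two with $a\ge\max(k/Z_v,1/(2\alpha))$, and the shifts of $q$ have absolute value at most $L^3k$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Batch comparison]\label{thm:batch}
There is a constant $\delta>0$ with the following property. Let $X$ be a list of at most $N$ strings of length at most $m\le N^\delta$. There is a random function $\Est_X(u,v)$, defined for substrings $u$ of members of $X$ and all strings $v$, such that
\[
\ed(u,v)\le\Est_X(u,v)\le O\Bigl(1+\frac{\log m\,\log\log N}{\log N}\Bigr)\ed(u,v).
\]
With probability at least $1-N^{-100}$ the following holds for every list $Y$ of at most $N$ strings of length at most $m$. In time $O(N^{2-\delta})$ we can build a data structure that returns $\Est_X(u,v)$ in time $O(\log N)$, for all such $u$ and all substrings $v$ of members of $Y$.
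\end{theorem}

It is important that $\Est_X$ does not depend on $Y$.

\section{The sampling routine}\label{sec:sample}

We first define the tables of $\SAMPLE$ in full and prove that they are accurate. Section~\ref{sec:time} shows that few of their entries have to be evaluated. ``With high probability'' means with probability $1-n^{-\omega(1)}$.

\subsection{Parameters and boxes}

Set
\[
\Gamma=64\alpha k,\qquad \tau=L^{-0.1},\qquad T=\lceil L^{0.9}\rceil,\qquad S=\lceil L/\ell^6\rceil,
\]
\[
\theta=\ell^{-22},\qquad \gamma=\theta^3,\qquad t=\ell^4/\gamma^2,\qquad \varepsilon=2^{-\ell^3},\qquad R=\varepsilon^{-3}.
\]
A \emph{box} is a pair $b=(v,q)$ whose shifts have absolute value at most $(2\,\mathrm{depth}(v)+1)\Gamma$. There are $n^{O(1)}$ boxes. Put
\[
c(b)=\min\{\Gamma,\ed(x_v,y_q)\},\qquad z(b)=|y_q|-|x_v| .
\]
Proposition~\ref{prop:conn} remains true with $c$ in place of $\ed$. A \emph{table} assigns a number to each box. It is \emph{sound} if it is at least $c$ everywhere.

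We reject at once if $\bigl||x|-|y|\bigr|>k$. Otherwise the root with the window $(0,|y|)$ is a box, the \emph{root box}.

\subsection{The coarse table}\label{sec:coarse}

\begin{lemma}\label{lem:coarse}
There are a number $A_0=2^{O(\ell^2)}$ and a random table $\kappa$ with values in $\{0,1,2,4,\dots,\Gamma\}$ such that, with high probability, $c\le\kappa\le A_0c$ on all boxes and $\kappa\le2\alpha c$ on boxes at leaves.
\end{lemma}

This is the method of~\cite{AKO}, with the analysis of~\cite[Section 3]{OAI}, adapted to an oracle.

\begin{proof}
Each box has a test at every level $a\in\{\frac12,1,\dots,\Gamma/2\}$, and passing will imply $c(b)\le a$. Let $\kappa(b)$ be the least $a\in\{\frac12,1,\dots,\Gamma\}$ such that all tests at levels $\ge a$ pass, with the value $\frac12$ replaced by $0$. Then $c\le\kappa$. A \emph{lookup with floor $f$} runs only the tests at levels above $f/2$. It returns $\kappa(b)$ or reports that $\kappa(b)\le f$.

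At a leaf, the test at level $a$ is the query with threshold $a/\alpha$. This gives $\kappa\le2\alpha c$.

For an internal node, let its \emph{big children} be its descendants $\ell$ levels down, or the leaves below it if there are fewer levels. There are at most $B=M^\ell$ of them. For $|\sigma|\le(2d+1)\Gamma$, let $c_v(\sigma)$ be the minimum of $\Gamma$ and the distance from $x_v$ to the window with both shifts $\sigma$. Define $T_v=c_v$ at leaves, and otherwise
\[
T_v(\sigma)=\sum_{i}h_i(\sigma),\qquad h_i(\sigma)=\min_{\sigma'}\{T_i(\sigma')+2|\sigma-\sigma'|\},
\]
where $i$ ranges over the big children. Proposition~\ref{prop:conn} gives $c_v\le T_v$. Conversely, suppose $c_v(\sigma)<\Gamma$ and $|\sigma|\le2d\Gamma$. Give each descendant the shift that an optimal alignment has at its left end. A leaf then pays at most twice the cost of its part of the alignment. A big child's shift differs from its parent's by at most the cost of the parent's part. Hence $T_v(\sigma)\le(2+2Bd)c_v(\sigma)$.

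For a \emph{precision} $a>0$ we construct estimates with
\begin{equation}\label{eq:coarse}
T_v/\phi-a\le\wt T^a_v\le2\alpha\phi\,T_v+a,\qquad\phi=(1+3/L)^h\le2,
\end{equation}
where $h=O(L/\ell^2)$ is the number of big levels below $v$. We compute $\wt T_v^a$ only on a grid of step $\max(1,\lfloor a/(BL^3)\rfloor)$, and extend it from the nearest grid point. As $T_v$ is $2B$-Lipschitz, this adds error at most $a/4$.

At a leaf we look up $\kappa$ with floor $a/2$, and use $0$ if it is at most the floor. At an internal node, each big child $i$ has a coin $u_i$, uniform in $\{1/B,2/B,\dots,1\}$. Put $a'=a/L^4$ and $t_i=a'u_i$. Estimate $T_i$ with precision $t_i/L^2$, and obtain $\wt h_i$ from this estimate by a left and a right sweep. Set
\[
\wt T^a_v=\sum_i\chi_i(\wt h_i),\qquad\text{where }\chi_i(h)=\one[h\ge t_i]\max(h,a').
\]
Suppose the big children satisfy \eqref{eq:coarse} with factor $\phi'$. Then $\chi_i(h_i^-)\le\chi_i(\wt h_i)\le\chi_i(h_i^+)$ for the numbers
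\[
h_i^-=\frac{h_i}{\phi'(1+L^{-2})},\qquad h_i^+=\frac{2\alpha\phi'h_i}{1-L^{-2}},
\]
which do not depend on the coins. For fixed $h$, the variable $\chi_i(h)$ has mean in $[h-a'/B,h]$ and variance at most $a'h$, and it is within $a'$ of its mean. By Bernstein's inequality, $\sum_i\chi_i(h_i^\pm)$ is within $\sum_ih_i^\pm/L+a/2$ of $\sum_ih_i^\pm$, except with probability $e^{-\Omega(L^3)}$. A union bound and induction give \eqref{eq:coarse} for all the estimates used.

The test of an internal box $b$ with left shift $\sigma$ passes at level $a$ if
\[
|z(b)|+2\bigl(\wt T_v^{a/8}(\sigma)+a/8\bigr)\le a.
\]
Passing implies $c(b)\le|z(b)|+T_v(\sigma)\le a$. If $c(b)\ge\Gamma/2$, then $\kappa(b)\le2c(b)$ trivially. Otherwise $|z(b)|\le c(b)$ and $c_v(\sigma)\le2c(b)<\Gamma$, so a failed test implies $a=O(\alpha Bd)\,c(b)$. Thus $A_0=O(LBd)$ suffices.
\end{proof}

We call $\kappa(b)$ the \emph{scale} of $b$. Let $G$ be the least power of two above $L^{10}A_0$. Boxes at leaves and boxes of scale $0$ are \emph{inert}: every table below equals $\kappa$ on them.

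For any other box $b=(v,q)$, put
\[
f=f(b)=\kappa(b)/G\le c(b)/L^{10},\qquad g=\max(1,f).
\]
Rounding an integer down to a multiple of $g$ moves it by at most $f$. An \emph{action} of $b$ is a list of boxes $b_i=(v_i,q_i)$, $1\le i\le M$, whose endpoints are multiples of $g$ and whose shifts are within $2\kappa(b)$ of the left shift of $b$. Such a box is \emph{tiny} if $\kappa(b_i)\le f$. For a table $F$, write $F^b(b_i)=f$ if $b_i$ is tiny, and $F^b(b_i)=F(b_i)$ otherwise. Define
\[
\cost_F(b_1,\dots,b_M)=\conn+\sum_iF^b(b_i),
\]
and let $(\cB F)(b)$ be the least cost of an action of $b$. If $F$ is sound, so is $\cB F$.

The algorithm improves the coarse table in \emph{passes}.

\begin{lemma}\label{lem:pass}
Given a table $U$ with $c\le U\le\min(\kappa,Ac)$, one pass produces, with high probability, a table $U'$ with $c\le U'\le\min\bigl(U,(9\alpha+A/4)c\bigr)$.
\end{lemma}

Starting from $U=\kappa$, after $O(\ell^2)$ passes we have $c\le U\le32\alpha c$. $\SAMPLE$ first looks up the root box with floor $k$, and accepts if its scale is at most $k$. Otherwise it accepts exactly when the final table is at most $32\alpha k$ on the root box. Since $\Gamma>32\alpha k$, this gives part 1 of Theorem~\ref{thm:sample}.

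\subsection{Registers and selectors}\label{sec:selectors}

A pass has rounds $j=1,\dots,S$, in which each box updates some registers. A \emph{register} is a sequence $V_0\ge V_1\ge\cdots$. In round $j$ it has a random \emph{trial} $\wt V\le V_{j-1}$, and $V_j$ is the average of $R$ independent trials. Probabilities in round $j$ are conditioned on all earlier rounds.

For a box $b$, an error is \emph{negligible} if it is at most $2^{O(\ell^2)}\varepsilon\kappa(b)$. We write $\lesssim$ for an inequality that holds up to a negligible error. A sum of $2^{O(\ell^2)}$ negligible errors is negligible, and is much smaller than $f(b)$. All trials of $b$ will be $O(M\kappa(b))$ in absolute value. By Hoeffding's inequality, with high probability every $V_j$ is negligibly far from $\E\wt V$, and we assume this from now on. Numbers are kept to $O(\log n)$ bits. The rounding errors are negligible, and so is the correction that keeps sequences nonincreasing.

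A trial is \emph{$\nu$-narrow} if it lies in some fixed interval of length $\nu$, except with probability $2^{O(\ell^2)}\varepsilon$. That interval then contains $V_j$, up to a negligible error.

A \emph{selector} with parameter $\sigma>0$ tracks the minimum of two nonincreasing sequences $a_j,a'_j$ of size $O(\lambda)$. It is an instance of optimistic online learning~\cite{RS}. Let $\xi_0=1$ and $V_0=a'_0$. For $j\ge1$ define
\[
\varphi_j(\xi;a,a')=(1-\xi)a+\xi a'+\tfrac\sigma2(\xi-\xi_{j-1})^2,\qquad
\Phi_j(a,a')=\min_{\xi\in[0,1]}\varphi_j(\xi;a,a').
\]
Let $\xi_j$ be the minimizer for $(a_j,a'_j)$, and let $\hat\xi_j$ be the minimizer for $(a_{j-1},a'_{j-1})$. Put $\Psi_j(a,a')=\varphi_j(\hat\xi_j;a,a')$. This is an affine function that is known before round $j$. We use two kinds of selector.
\begin{itemize}
\item A \emph{plain} selector outputs $V_j=\Psi_j(a_j,a'_j)$.
\item A \emph{guarded} selector has inputs with $\nu$-narrow trials $\wt a\le a_{j-1}$ and $\wt a'\le a'_{j-1}$, whose means are negligibly far from $a_j$ and $a'_j$. It is the register with trial
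\[
\wt V=\min\{V_{j-1},\ \Psi_j(\wt a,\wt a'),\ \Phi_j(\wt a,\wt a')+3\nu\}.
\]
\end{itemize}
The affine term follows small changes of the inputs without bias. The last term follows large changes, and its margin $3\nu$ protects against noise. Let $\Sigma=\min\bigl(\sum_{j=1}^Sa_j,\sum_{j=1}^Sa'_j\bigr)$.

\begin{lemma}\label{lem:selector}
\begin{enumerate}
\item If $|a_j-a'_j|\le\nu$ for all $j\ge0$, then the output of a plain selector is nonincreasing and satisfies
\[
\min(a_j,a'_j)\le V_j\le\max(a_j,a'_j)+\frac{\nu^2}{2\sigma},\qquad
\sum_{j=1}^SV_j\le\Sigma+\frac\sigma2+O(\lambda\nu/\sigma).
\]
\item The trial of a guarded selector is $\nu$-narrow, and for $j\ge1$,
\[
\min(a_j,a'_j)\lesssim V_j\lesssim\min(a_j,a'_j)+\frac\sigma2+4\nu,\qquad
\sum_{j=1}^SV_j\lesssim\Sigma+\frac\sigma2+O\bigl(\lambda\sqrt{\nu/\sigma}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\Phi_j$ and $\Psi_j$ are monotone and $1$-Lipschitz in the maximum norm. Also $\min(a,a')\le\Phi_j(a,a')\le\min(a,a')+\sigma/2$. Without arguments, $\Phi_j$ and $\Psi_j$ denote the values at $(a_j,a'_j)$. Put $\Phi_0=a'_0$ and $\Delta_j=|(a_j-a'_j)-(a_{j-1}-a'_{j-1})|$. Monotonicity of the inputs gives $\sum_j\Delta_j=O(\lambda)$. We use three facts:
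\begin{equation}\label{eq:selector}
\Psi_j(a_{j-1},a'_{j-1})\le\Phi_{j-1},\qquad
0\le\Psi_j-\Phi_j\le\frac{\Delta_j^2}{2\sigma},\qquad
\sum_{j=1}^S\Phi_j\le\Sigma+\frac\sigma2 .
\end{equation}
The first follows by comparing with $\xi=\xi_{j-1}$. The second follows from $\sigma$-strong convexity in $\xi$. For the third, strong convexity gives, for each $\xi\in\{0,1\}$,
\[
\Phi_j\le(1-\xi)a_j+\xi a'_j+\tfrac\sigma2\bigl((\xi-\xi_{j-1})^2-(\xi-\xi_j)^2\bigr),
\]
and this telescopes. Part 1 follows from \eqref{eq:selector}, because $\Delta_j\le2\nu$ and $|\hat\xi_j-\xi_{j-1}|\le\nu/\sigma$.

For part 2, the trial is a monotone $1$-Lipschitz function of the input trials, so it is $\nu$-narrow. We prove by induction on $j$ that
\begin{equation}\label{eq:guard}
\Phi_j\lesssim V_j\lesssim\min(\Psi_j,\Phi_j+4\nu).
\end{equation}
We always have $\Psi_j(\wt a,\wt a')\le\Phi_{j-1}\lesssim V_{j-1}$, so the term $V_{j-1}$ has a negligible effect on the trial. Up to negligible errors, $\Psi_j(\wt a,\wt a')$ has mean $\Psi_j$. Outside the exceptional event, $\Psi_j(\wt a,\wt a')$ and $\Phi_j(\wt a,\wt a')$ are within $\nu$ of $\Psi_j$ and $\Phi_j$. This gives the upper bound in \eqref{eq:guard}.

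For the lower bound there are two cases. If $\Psi_j\le\Phi_j+\nu$, then the affine term is the smaller one, and the mean of the trial is $\Psi_j\ge\Phi_j$. If $\Psi_j>\Phi_j+\nu$, then both terms are at least $\Phi_j$. This proves \eqref{eq:guard}. Finally,
\[
V_j-\Phi_j\lesssim\min\bigl(\Delta_j^2/(2\sigma),\,4\nu\bigr)\le\Delta_j\sqrt{2\nu/\sigma},
\]
and we sum over $j$.
\end{proof}

\subsection{The mechanics of a pass}\label{sec:mechanics}

{\bf Proxies.} Let $U_0=U$ and $U_{i+1}=\min(U_i,\cB U_i)$, and put $w=\frac1T\sum_{i=0}^{T-1}U_i$. Then $c\le w\le U$. Averaging the inequalities $U_{i+1}(b)\le\cost_{U_i}(b_1,\dots,b_M)$ shows that every action of $b$ satisfies
\begin{equation}\label{eq:proxy}
\cost_w(b_1,\dots,b_M)\ge w(b)-U(b)/T .
\end{equation}

\medskip\noindent{\bf Bands.} Fix a box $b=(v,q)$ that is not inert, and write $w,z$ for $w(b),z(b)$. For $1\le i<M$ and an integer $p$, let $P_i(p)$ be the minimum over all actions of
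\[
|q_1^--q^-|+\sum_{e=1}^{i-1}|q^-_{e+1}-q^+_e|+|p-q_i^+|+\sum_{e=1}^iw^b(b_e).
\]
The function $P_i$ is $1$-Lipschitz. Let $\delta_i(p)=p-q^--|x_{v_1}\cdots x_{v_i}|$ be the change of shift up to the $i$th cut. The \emph{band} $D_i$ is the set of multiples $p$ of $g$ with
\[
|\delta_i(p)|\le2\kappa(b)\qquad\text{and}\qquad\bigl|\delta_i(p)-(z/w)P_i(p)\bigr|\le\tau w .
\]
Let $D_0$ and $D_M$ each contain one point, namely $q^-$ and $q^+$ rounded down to multiples of $g$. Each band has $O(G)$ points. If $|z|\le w/2$, then each band has diameter at most $4\tau w$. So any two pairs in $D_{i-1}\times D_i$ are within $\rho=8\tau w$ of each other.

Consider the boxes $(v_i,(p,p'))$ with $p\in D_{i-1}$, $p'\in D_i$ and $p\le p'$. Let $\lambda_i$ be $w/M$ plus the minimum of $w^b$ over these boxes. Those with $w^b\le\lambda_i$ are the \emph{cells} of child $i$. A cell is \emph{live} if it is not tiny and its proxy is at least $\theta\lambda_i$. Put $\Lambda=\sum_i\lambda_i\ge w$. We call $b$ \emph{banded} if $|z|\le w/2$, every child has a cell, and $\Lambda\le3w$.

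\medskip\noindent{\bf Rounds.} The rounds produce tables $F_0\ge F_1\ge\dots\ge F_S$, and the pass outputs $U'=\min(U,F_S)$. For a box $b$ that is not inert, put
\[
o_0=f+w,\qquad o_j=f+\min\{w,(\cB F_{j-1})(b)\}.
\]
The value $o_j$ is known before round $j$. If $b$ is not banded, then $F_j(b)=o_j$. For such a box, and for an inert box, the trial is simply the value $F_j(b)$. For a banded box, $F_j(b)$ is built in five steps.

\begin{enumerate}
\item \emph{Inputs.} For a live cell $b'$, let $r_j(b')=F_j(b')$, with the trial of $F_j(b')$. For any other cell, let $r_j(b')=F^b_{j-1}(b')$, which is known in advance. For all cells, $r_0=F_0^b$.

\item \emph{Levels.} Child $i$ has a register $\mu_i$. Its initial value is the minimum of $r_0$ over the cells of child $i$. Its trial is $\min\{\mu_{i,j-1},\ \min_{b'}\wt r(b')+\gamma\lambda_i\}$.

\item \emph{Envelopes.} For each $(p,p')\in D_{i-1}\times D_i$ there is a register $E_i(p,p')$. If the pair defines a cell $b'$, this is the guarded selector with inputs $r(b')$ and $\mu_i+\rho$, and parameters $\sigma=\theta\lambda_i$, $\nu=\gamma\lambda_i$. Otherwise it is $\mu_i+\rho$.

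\item \emph{The circuit.} For each dyadic range $(i,i']$ of children, and $p\in D_i$, $p'\in D_{i'}$, define a sequence $V_{i,i'}(p,p')$. If $i'=i+1$, it is $E_{i'}(p,p')$. Otherwise let $h$ be the middle of the range. Combine the sums $V_{i,h}(p,p'')+V_{h,i'}(p'',p')$, for $p''\in D_h$, by a balanced binary tree of plain selectors with $\sigma=\sqrt\theta\,(\lambda_{i+1}+\dots+\lambda_{i'})$. A path through the circuit meets $O(\ell^3)$ selectors. Let $\beta_j$ be $3f$ plus the value of $V_{0,M}$ in round $j$.

\item \emph{Output.} $F(b)$ is the guarded selector with inputs $\beta$ and $o$, and parameters $\sigma=\theta w$, $\nu=\gamma w$. Its trial is raised to $-w$ if it falls below that value.
\end{enumerate}

It remains to define the trial of $\beta$. This is where we sample. In round $j$ the circuit is an affine function of the envelopes, known in advance. Its coefficients on the envelopes of child $i$ form a probability distribution $\omega_i$. Let $H$ be $3f$ plus the value of this function at the envelopes of round $j-1$. By \eqref{eq:selector}, $H\le\beta_{j-1}$.

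Let $\pi_i$ be $\lambda_i/\Lambda$ rounded up to a power of two. For each child $i$ and each $e\in\{1,\dots,t\}$, take a coin $u_{i,e}$, uniform in $\{\frac1{4M},\frac2{4M},\dots,1\}$, and an independent \emph{copy} of the coins below $v_i$. That copy determines trials $\wt E^{\,e}_i$ of all envelopes of child $i$. Set
\begin{equation}\label{eq:trial}
\wt\beta=H-\frac1t\sum_{i,e}\frac{\one[u_{i,e}\le\pi_i]}{\pi_i}\sum_{p,p'}\omega_i(p,p')\bigl(E_{i,j-1}(p,p')-\wt E^{\,e}_i(p,p')\bigr).
\end{equation}
A copy is evaluated only if $u_{i,e}\le\pi_i$. All boxes at a node use the same coins, and each round uses new coins.

\subsection{The properties enforced by a pass}

\begin{lemma}\label{lem:rounds}
The tables $F_j$ are sound and nonincreasing in $j$, and $F_0(b)\le w(b)+f(b)$ for boxes that are not inert. If $b$ is banded, then
\begin{equation}\label{eq:wide}
\sum_{j=1}^SF_j(b)\le\sum_{j=1}^So_j+O(\theta w).
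\end{equation}
If moreover $b_1,\dots,b_M$ are cells of $b$ with matching consecutive endpoints, then
\begin{equation}\label{eq:band}
\sum_{j=1}^SF_j(b)\le\sum_{j=1}^S\Bigl(4f+\sum_iF^b_j(b_i)\Bigr)+O(\ell^{-8}w).
\end{equation}
\end{lemma}

\begin{proof}
We use induction on the round and on the height. The claims are clear for boxes that are not banded, so let $b$ be banded.

\emph{Narrowness.} Trials of cells of child $i$ lie in $[-\lambda_i,2\lambda_i]$, so the inner sum in \eqref{eq:trial} lies in $[0,O(\lambda_i)]$. Thus $\wt\beta\le\beta_{j-1}$, and the $Mt$ terms of \eqref{eq:trial} are independent. Each term is $O(w/t)$ and their total mean is $O(w)$, so their total variance is $O(w^2/t)$. By Bernstein's inequality, $\wt\beta$ is within $\gamma w/2$ of its mean except with probability $e^{-\Omega(\ell^4)}\le\varepsilon$. By linearity, its mean is negligibly far from $\beta_j$.

Hence the trial of $F(b)$ is $\gamma w$-narrow with exceptional probability at most $\varepsilon$. This bound does not use narrowness at the children, so exceptional probabilities do not accumulate along the tree. The same bound applies to the live cells. A union bound over the $O(G^2)$ cells shows that the inputs and the level of child $i$ are $\gamma\lambda_i$-narrow. So Lemma~\ref{lem:selector} applies to all the guarded selectors. The truncation in step 5 has a negligible effect, because it acts only on the exceptional event.

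\emph{Soundness.} Let $m_{i,j}$ be the minimum of $r_j$ over the cells of child $i$. Narrowness gives $m_{i,j}\lesssim\mu_{i,j}\lesssim m_{i,j}+2\gamma\lambda_i$. Since $\rho\le8\tau M\lambda_i\le\gamma\lambda_i$, Lemma~\ref{lem:selector} gives
\begin{equation}\label{eq:close}
m_{i,j}\lesssim E_{i,j}(p,p')\le m_{i,j}+\theta\lambda_i .
\end{equation}
The inputs are sound, and all pairs in $D_{i-1}\times D_i$ are within $\rho$ of each other. So for each pair there is a cell $(v_i,q')$ with
\[
c(v_i,q')+|(p,p')-q'|\lesssim E_{i,j}(p,p').
\]
A plain selector is at least the smaller of its inputs. Hence $\beta_j-3f\ge\sum_iE_{i,j}(p_{i-1},p_i)$ for some points $p_i\in D_i$. Proposition~\ref{prop:conn} now gives $c(b)+f\lesssim\beta_j$. Also $o_j\ge c(b)+f$. Therefore $F_j(b)\ge c(b)$.

\emph{The sums.} Lemma~\ref{lem:selector} for the output selector gives \eqref{eq:wide}, and also $\sum_jF_j(b)\le\sum_j\beta_j+O(\theta w)$.

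Consider a range of children, and let $\Lambda'$ be the sum of its $\lambda_i$. We claim that in round $j$ all circuit values for this range exceed $\sum_im_{i,j}$, summed over the range, by an amount between $0$ and $2\theta\Lambda'$, up to negligible errors. By \eqref{eq:close}, the envelopes satisfy this with $\theta$ in place of $2\theta$. Taking sums preserves the relative bound. Each plain selector, used with $\nu=3\theta\Lambda'$, adds $O(\theta^{3/2})$ to it. The claim follows because $\ell^3\theta^{3/2}=o(\theta)$.

So each plain selector exceeds either of its inputs by $O(\sqrt\theta\,\Lambda')$ in total over the rounds. Follow the cells $b_1,\dots,b_M$ through the circuit. The plain selectors contribute $O(\ell^3\sqrt\theta\,\Lambda)=O(\ell^{-8}w)$. The envelope of $b_i$ exceeds $r(b_i)$ by $O(\theta\lambda_i)$ in total. Finally, $r(b_i)$ differs from $F^b(b_i)$ only if $b_i$ is neither tiny nor live. It then lags by one round, which costs at most $F_0(b_i)\le2\theta\lambda_i$ in total. This proves \eqref{eq:band}.
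\end{proof}

\subsection{Proof of Lemma~\ref{lem:pass}}

Fix a box $b_0$ that is not inert, and put $c_0=c(b_0)$. We build a \emph{comparison tree} of boxes rooted at $b_0$. It is used only in the analysis. A box $b$ in it is \emph{terminal} if it is tiny for its parent, is inert, or satisfies one of
\[
c(b)\ge\Gamma/4,\qquad w(b)\le2|z(b)|,\qquad w(b)\le U(b)/16 .
\]
On a tiny box we read all tables, including $c$, as the parent's $f$.

If $b$ is not terminal, cut an optimal alignment for $b$ at the boundaries of $x_{v_1},\dots,x_{v_M}$. Round the $M+1$ resulting positions in $y$ down to multiples $p_0\le\dots\le p_M$ of $g$. The children of $b$ are the boxes $b_i=(v_i,(p_{i-1},p_i))$. They form an action with connection cost at most $2f$, and
\[
\sum_ic(b_i)\le c(b)+3Mf\le(1+L^{-9})c(b).
\]
Consequently, over any antichain of the tree, the values of $c$ sum to at most $2c_0$, and those of $w$ and $U$ to at most $2Ac_0$. Each terminal box has $w\le4\alpha c$ or $w\le U/16$. Hence
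\begin{equation}\label{eq:terminal}
\sum_{b\text{ terminal}}w(b)\le(8\alpha+A/8)\,c_0 .
\end{equation}

\medskip\noindent{\bf Step 1. Most boxes are straight.}
Let $b$ be nonterminal. Write $w_i=w(b_i)>0$ and $z_i=z(b_i)$, so that $|z_i|\le w_i$. Put $\bar w=\sum_iw_i$ and $\bar z=\sum_iz_i$, so that $|\bar z-z|\le f$. Let $\eta=18w/T$, which is at least $U(b)/T+2f$. Define
\[
X=\bar w-w+\eta,\qquad
Y=\sum_iw_i\Bigl(\frac{z_i}{w_i}-\frac{\bar z}{\bar w}\Bigr)^2=\sum_i\frac{z_i^2}{w_i}-\frac{\bar z^2}{\bar w}.
\]
By \eqref{eq:proxy} we have $X\ge0$, and so $|\bar w-w|\le X+\eta$. Call $b$ \emph{straight} if $X+Y\le\tau^2w/10$.

On the cone $|z|\le w$, the function $z^2/w$ is $2$-Lipschitz in $z$ and $1$-Lipschitz in $w$. Hence $\bar z^2/\bar w\ge z^2/w-X-2\eta$. With $\psi=z^2/w+2w$, this gives
\[
X+Y\le\sum_i\psi(b_i)-\psi(b)+4\eta .
\]
Sum over all nonterminal boxes. The $\psi$ terms telescope, and $\psi\le3w$ on terminal boxes other than $b_0$. So
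\[
\sum_b(X+Y)=O(1+d/T)\,Ac_0=O(L^{0.1})\,Ac_0.
\]
A box that is not straight has $w+\bar w=O(\tau^{-2})(X+Y)$. Therefore
\begin{equation}\label{eq:bent}
\sum_{b\text{ not straight}}(w+\bar w)=O(L^{0.3})\,Ac_0 .
\end{equation}

\medskip\noindent{\bf Step 2. A straight box is banded, and its children are cells.}
Let $\bar w_i$ and $\bar z_i$ be the sums over the first $i$ children. Clearly $P_i(p_i)\le\bar w_i+f$. Continue a minimizer for $P_i(p_i)$ with $b_{i+1},\dots,b_M$. By \eqref{eq:proxy} for the resulting action, $P_i(p_i)\ge\bar w_i-X$. The Cauchy--Schwarz inequality gives $|\bar z_i-(\bar z/\bar w)\bar w_i|\le\sqrt{\bar wY}$. We also have $|\delta_i(p_i)-\bar z_i|\le f$, and
\[
\Bigl|\frac{\bar z}{\bar w}-\frac zw\Bigr|\,\bar w_i\le f+X+\eta .
\]
Combining these bounds and using $\bar w\le2w$,
\[
\bigl|\delta_i(p_i)-(z/w)P_i(p_i)\bigr|\le\sqrt{\bar wY}+2X+3\eta\le\tau w .
\]
So $p_i\in D_i$ for all $i$. It follows that $\lambda_i\le w_i+w/M$, and so $\Lambda\le3w$.

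Now replace $b_i$ by the box that defines $\lambda_i$. This adds at most $\rho$ to the connection cost. By \eqref{eq:proxy}, $w_i\le\lambda_i-w/M+\rho+X\le\lambda_i$. Hence $b_i$ is a cell.

\medskip\noindent{\bf Step 3. Summing over the tree.}
For a nonterminal box $b$, consider
\[
\sum_{j=1}^S\Bigl(F_j(b)-\sum_iF_j(b_i)\Bigr).
\]
If $b$ is straight, \eqref{eq:band} bounds this by $4fS+O(\ell^{-8}w)$. Otherwise we use $o_j\le3f+\sum_iF_{j-1}(b_i)$, together with \eqref{eq:wide} if $b$ is banded, to bound it by $3fS+O(w+\bar w)$.

Add these bounds over the tree, and use \eqref{eq:terminal} and \eqref{eq:bent}. As $F_j$ is nonincreasing,
\[
F_S(b_0)\le\frac1S\sum_{j=1}^SF_j(b_0)
\le(1+o(1))(8\alpha+A/8)\,c_0+O\Bigl(\frac{d\ell^{-8}+L^{0.3}}{S}\Bigr)Ac_0 .
\]
The last term is $o(Ac_0)$, so the total is at most $(9\alpha+A/4)c_0$. Soundness was proved in Lemma~\ref{lem:rounds}.\qed

\subsection{Time analysis}\label{sec:time}

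The computation has $O(\ell^2(S+T))=O(L/\ell^4)$ \emph{stages}: the coarse table, the tables $U_i$, and the rounds. We evaluate on demand and store all results. A \emph{task} is one coarse estimate $\wt T_v^a$, one lookup of $\kappa$, the data of one box in one stage, or one trial of one box. The trial coins are indexed by the round, the node where the trial is launched, the repetition number, and the sequence of children and copies that leads down from that node.

A task calls other tasks in three ways.
\begin{itemize}
\item A \emph{jump} calls an earlier stage, launches the $R$ trials of the current round, or passes between a lookup and a coarse estimate. It stays at the node or moves to a child. Tiny boxes are only looked up, with floor $f$. So a jump reduces the current scale, floor or precision by a factor of at most $J=2^{O(\ell^2)}$. We choose $J$ large enough to absorb the conversions between $\kappa$, $w$ and oracle thresholds, since $\kappa/A_0\le w\le\kappa$.
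\item A \emph{sampling step} passes from a trial of $b$ to a trial of a live cell $b'$, in a copy with coin $u\le\pi_i$. Then $w(b')\ge\theta\lambda_i\ge\theta u\,w(b)/2$. So the proxy shrinks by a factor of at most $2/(\theta u)$, which has expectation $O(\ell/\theta)$.
\item A \emph{coarse step} passes to a big child with coin $u$. It divides the precision by $L^6/u$, which has expectation $L^{O(1)}$.
\end{itemize}

A \emph{route} is a possible sequence of calls starting at the root. It records the nodes, stages, repetitions and copies, but not the windows. Its \emph{weight} is $J$ times the product of the factors above. Let $Z_v$ be the total weight of the routes that end at $v$.

A route has $O(L/\ell^4)$ jumps, and each can be specified in $2^{O(\ell^3)}$ ways. It has at most $d$ sampling steps, each with $t$ choices of copy, and $O(L/\ell^2)$ coarse steps. The coins along it are independent. Therefore
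\[
\E Z_v\le2^{O(L/\ell)}\cdot O(t\ell/\theta)^{d}=2^{O(L\log\ell/\ell)} .
\]
The number of routes to $v$ obeys the same bound, so the numbers $Z_v$ can be computed within the stated time.

The root box is refined only if its scale exceeds $k$. So along a route of weight $Z$, all scales, floors, precisions and thresholds are at least $k/Z$. All shifts are at most $(2d+1)\Gamma\le L^3k$. This proves part 3 of Theorem~\ref{thm:sample}.

At a given node, the boxes that occur in actions of parents of scale $\kappa$ lie on a grid of step $\max(1,\kappa/G)$ and have $|z|\le4\kappa$. There are $O(dG^2\Gamma/\kappa)$ of them. Summing over $\kappa\ge k/Z$, each route accounts for $2^{O(\ell^2)}Z$ boxes. Each of their tasks takes $2^{O(M\ell^2)}=2^{o(L/\ell)}$ steps apart from its calls, even if we enumerate all actions. A coarse estimate on the route has $2^{O(\ell^2)}Z$ grid points, and takes $2^{O(\ell^2)}Z$ steps. This proves part 2 and completes the proof of Theorem~\ref{thm:sample}.

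\section{The batch routine}\label{sec:batch}

This section proves Theorem~\ref{thm:batch} and has its own notation. Let $\Xi=N^{\delta_0}$, and assume $m\le\Xi$. The exponents in all bounds of the form $\Xi^{O(1)}$ are absolute. We choose the constant $\delta_0$ last, so that all such bounds are at most $N^{0.1}$. Put
\[
A=\Xi^{40},\qquad N'=N(m+1),\qquad h=\Bigl\lfloor\frac{c\log N}{\log\log N}\Bigr\rfloor,\qquad K=\max\Bigl(1,\Bigl\lceil\frac{\log m}h\Bigr\rceil\Bigr),
\]
where $c>0$ is small in terms of $\delta_0$. Substrings at different positions count as different objects.

\subsection{The dictionary}

From $X$ alone we build sets of words $P_0\subseteq\dots\subseteq P_K$. Write $\rho_i(u)=\min_{p\in P_i}\ed(u,p)$ and $\alpha_i=1+220i$. The set $P_0$ contains the empty word and every symbol that occurs in at least $N/A$ members of $X$.

At level $i\ge1$, let $\mu=2^{(i-1)h}$. Given a substring $u$ with $|u|\le2^{ih}$, cut it into blocks of length $\mu$, the last possibly shorter. Replace each block by a nearest word of $P_{i-1}$. Call the result $\hat u$, and the total cost of the replacements $e(u)$. Since the empty word is available, $|\hat u|\le2|u|$.

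Start with $P_i=P_{i-1}$. For every length $\lambda\le\min(m,2^{ih})$ and every integer $0\le r<\lambda$, do the following. Let $U$ be the set of substrings $u$ of members of $X$ with $|u|=\lambda$ and $e(u)\le\alpha_{i-1}r$. Say that $u$ is \emph{close} to $u'$ if
\[
\ed(u,\hat u')\le e(u')+220r .
\]
Draw $\lceil A^2\log^2N\rceil$ random elements $u'$ of $U$. If one of them has at least $N'/(8A^2)$ elements of $U$ close to it, add $\hat u'$ to $P_i$, delete those elements from $U$, and repeat. Otherwise stop. Every deleted $u$ satisfies $\rho_i(u)\le\alpha_ir$.

Each pair $(\lambda,r)$ adds at most $8A^2$ words. So $|P_K|=\Xi^{O(1)}$, and the construction takes time $N\Xi^{O(1)}$. Suppose $U$ contains at least $N'^2/(4A^2)$ close pairs. Then a random $u'$ succeeds with probability at least $1/(8A^2)$. So, with probability at least $1-N^{-100}$, every final set $U$ satisfies
\begin{equation}\label{eq:sparse}
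\#\{(u,u')\in U^2:u\text{ is close to }u'\}<N'^2/(4A^2).
\end{equation}
We assume this from now on. Let $p(u)$ be a nearest word to $u$ in $P_K$, and define
\[
\Est_X(u,v)=\begin{cases}\ed(u,v)&\text{if }\alpha_K\,\ed(u,v)<\rho_K(u),\\ \rho_K(u)+\ed(p(u),v)&\text{otherwise.}\end{cases}
\]
The triangle inequality gives $\ed\le\Est_X\le(2\alpha_K+1)\ed$, as required. The difficulty is to find the pairs to which the first case applies.

\begin{lemma}\label{lem:list}
Fix $i,\lambda,r$ and the final set $U$. Let $V$ be the set of substrings of members of $Y$ that have a given length $\lambda'\le2\lambda$. In time $O(N^2\Xi^{-17})$ we can list a subset of $U\times V$ that contains every pair with $\ed(u,v)\le r$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:batch} from Lemma~\ref{lem:list}]
Mark a pair of strings in $X\times Y$ if they share a symbol outside $P_0$. Also mark it if it contains a pair of substrings listed by Lemma~\ref{lem:list}, for some $i,\lambda,r,\lambda'$. This marks $O(N^2\Xi^{-13})$ pairs.

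We claim that if $u,v$ are substrings of an unmarked pair and $|u|\le2^{ih}$, then $\rho_i(u)\le\alpha_i\,\ed(u,v)$. For $i=0$ this is immediate. Let $i\ge1$ and $r=\ed(u,v)$. If $r\ge|u|$, the empty word suffices. Otherwise $|v|\le2|u|$. Cut an optimal alignment at the block boundaries of $u$. The induction hypothesis gives $e(u)\le\alpha_{i-1}r$, so $u$ was initially in the set $U$ for $(|u|,r)$. As $(u,v)$ was not listed, $u$ was deleted from $U$. This proves the claim.

So the first case of $\Est_X$ occurs only in marked pairs. For these we compute the distances between all pairs of substrings, in time $O(m^6)$ per marked pair. We also tabulate $\ed(p,v)$ for all $p\in P_K$ and all substrings $v$ of members of $Y$. The total time is $O(N^2/\Xi)$, and a query is a lookup.
\end{proof}

\subsection{Transcripts}

We turn to Lemma~\ref{lem:list}. Let $H=h+1$. Halve the interval of positions of $v$ repeatedly, to obtain a complete binary tree of height $H$. Its leaves have length at most $\mu$.

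A \emph{label} of a node $J$ is a pair $(I,b)$, where $I$ is an interval of positions of $u$ and $b\ge0$ is an integer budget. The label is \emph{true} for $(u,v)$ if $\ed(u_I,v_J)\le b$. The root has the label consisting of all positions of $u$ and the budget $r$.

Let $J$ have children $J_1,J_2$ and label $(I,b)$, and put $g=\max(1,\lfloor b/H\rfloor)$. An \emph{option} is a pair of labels $(I_1,b_1),(I_2,b_2)$ for the children, such that:
\begin{itemize}
\item $I$ is the concatenation of $I_1$ and $I_2$, and $\bigl||I_1|-|J_1|\bigr|\le b+g$;
\item $|I_1|$, $b_1$ and $b_2$ are multiples of $g$, and $b_1+b_2\le(1+4/H)b$.
\end{itemize}
There are $O(H^3)$ options. A true label has an option whose two labels are true. To find it, cut an optimal alignment, round the cut down, and round the two costs up. The budgets then sum to at most $b+4(g-1)$.

A \emph{transcript} is a path down from the root, together with a chosen option at each node that it leaves. We write $\omega o1$ and $\omega o2$ for the two extensions of a transcript $\omega$ by an option $o$. The set $\Omega$ of transcripts has size $H^{O(H)}$, which is at most $\Xi$ by the choice of $c$.

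A \emph{feature} is a function $f=\ed(\cdot,p)$, where $p$ is a substring of a concatenation of three words of $P_{i-1}$. The set $\mathcal F$ of features has size $\Xi^{O(1)}$, and it includes the length function. For a transcript $\omega$ that ends at a leaf $J$ with label $(I,b)$, put
\[
B(v,\omega,f)=\{u\in U:|f(u_I)-f(v_J)|>b\}.
\]
If this label is true for $(u,v)$, then $u\notin B(v,\omega,f)$.

We consider \emph{systems} $\phi=(\phi_\omega)_{\omega\in\Omega}$ of real functions on $U$ such that, for every transcript $\omega$ that does not end at a leaf and each of its options $o$,
\begin{equation}\label{eq:flow}
\phi_{\omega o1}=\phi_{\omega o2},\qquad\phi_\omega=\sum_o\phi_{\omega o1}.
\end{equation}

\begin{lemma}\label{lem:refute}
Suppose $u\in U$ is not close to $u'\in U$. Then there is a set $\mathcal T$ of triples $(\omega,\omega',f)$, where $\omega,\omega'$ end at leaves and $f\in\mathcal F$, with the following properties.
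\begin{enumerate}
\item Every system satisfies $\phi_{\mathrm{root}}(u)\phi_{\mathrm{root}}(u')=\sum_{\mathcal T}\phi_\omega(u)\phi_{\omega'}(u')$.
\item For each triple and every $v\in V$, either $u\in B(v,\omega,f)$ or $u'\in B(v,\omega',f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the blockwise optimal alignment of $u'$ with $\hat u'$. Map each cut position of $u'$ to a matching cut position of $\hat u'$, sending block boundaries to word boundaries. An interval $I'$ then has an image $\pi(I')$, which is a substring of $\hat u'$, and a share $e(I')$ of the cost. We have $\ed(u'_{I'},\pi(I'))\le e(I')$. Put
\[
D(I,I')=\ed(u_I,\pi(I'))-e(I').
\]
This is subadditive when $I$ and $I'$ are both split in two.

Call two transcripts that end at the same node of height $j$, with labels $(I,b)$ and $(I',b')$, \emph{refutable} if
\[
D(I,I')>2(1+4/H)^j(b+b').
\]
The root paired with itself is refutable, because $220>4\exp(4)$ and $u$ is not close to $u'$. If $\omega,\omega'$ are refutable, then for each pair of options $o,o'$, subadditivity gives a side $a\in\{1,2\}$ for which $\omega oa,\omega'o'a$ are refutable. By \eqref{eq:flow}, the product $\phi_\omega(u)\phi_{\omega'}(u')$ is the sum of the products for these chosen pairs. Expanding down to the leaves gives the identity in part 1.

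It remains to choose a feature for a refutable pair at a leaf $J$. If $\bigl||I|-|J|\bigr|>b$ or $\bigl||I'|-|J|\bigr|>b'$, we take the length function. Otherwise we claim that $|I'|\le2\mu$. If not, then $b'\ge|I'|-\mu>|I'|/2>\mu$, and
\[
D(I,I')\le\ed(u_I,u'_{I'})\le\max(\mu+b,\,2b')\le2(b+b'),
\]
a contradiction. So $I'$ meets at most three blocks, and $f=\ed(\cdot,\pi(I'))$ is a feature. It satisfies $f(u_I)-f(u'_{I'})\ge D(I,I')>b+b'$. No value $f(v_J)$ can be within $b$ of $f(u_I)$ and within $b'$ of $f(u'_{I'})$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:list}}

For functions on $U$, use the inner product $\langle a,b\rangle=\frac1{N'}\sum_ua(u)b(u)$. For matrices indexed by $U^2$, use the analogous inner product with factor $1/N'^2$. We maintain a list $\mathcal H$ of functions on $U$, initially empty. A system $\phi$ is \emph{feasible for $v$} if
\[
\langle\phi_{\mathrm{root}},\one\rangle=1,\qquad
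\langle\one_{B(v,\omega,f)}\,\phi_\omega,\ \chi\rangle=0
\]
for all leaf transcripts $\omega$, all $f\in\mathcal F$ and all $\chi\in\mathcal H$. These conditions define an affine space. Let $\phi^v$ be its point of least norm, and let $Q_v=\sum_\omega\|\phi^v_\omega\|^2$. Put $Q_v=\infty$ if the space is empty. Call $v$ \emph{settled} if $Q_v>A$.

Let $\mathcal W$ be the span of $\one$ and of all functions $\chi(u)\,\one[f(u_I)=a]$, over $\chi\in\mathcal H$, features $f$, intervals $I$ and integers $a$. Projecting every $\phi_\omega$ onto $\mathcal W$ preserves feasibility, so $\phi^v_\omega\in\mathcal W$. We will keep $|\mathcal H|=\Xi^{O(1)}$, and so $\dim\mathcal W=\Xi^{O(1)}$. After computing a Gram matrix once, we can find each $\phi^v$ in time $\Xi^{O(1)}$.

\medskip\noindent{\bf Step 1. Almost every $v$ can be settled.}
Let $V'$ be the set of unsettled strings, and suppose $|V'|>N'/A$. Below, expectations are over $V'$. Put
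\[
y^v_{\omega,f}=\one_{B(v,\omega,f)}\,\phi^v_\omega,\qquad \eta=\frac1{36A\,|\Omega|^4|\mathcal F|^2}.
\]
We claim that for some $\omega$, $f$ and $v_0\in V'$,
\begin{equation}\label{eq:violation}
\E_v\langle y^v_{\omega,f},y^{v_0}_{\omega,f}\rangle^2>\eta^2 .
\end{equation}
Suppose not. Then for any functions $a^v$ with $\|a^v\|^2\le A$,
\begin{equation}\label{eq:small}
\bigl\|\E_v\,y^v_{\omega,f}\otimes a^v\bigr\|^2=\E_{v,v'}\langle y^v_{\omega,f},y^{v'}_{\omega,f}\rangle\langle a^v,a^{v'}\rangle\le A\eta .
\end{equation}
Consider the matrix $\mathcal G=\E_v\,\phi^v_{\mathrm{root}}\otimes\phi^v_{\mathrm{root}}$. It satisfies $\langle\mathcal G,\one\rangle=1$ and $\|\mathcal G\|\le A$.

If $u$ is not close to $u'$, Lemma~\ref{lem:refute} writes $\mathcal G(u,u')$ as a sum of terms $\E_v\,\phi^v_\omega(u)\phi^v_{\omega'}(u')$. By part 2 of that lemma and inclusion--exclusion, each term equals the $(u,u')$ entry of
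\[
\E_v\bigl[y^v_{\omega,f}\otimes\phi^v_{\omega'}+\phi^v_\omega\otimes y^v_{\omega',f}-y^v_{\omega,f}\otimes y^v_{\omega',f}\bigr].
\]
This matrix does not depend on $(u,u')$, and by \eqref{eq:small} its norm is at most $3\sqrt{A\eta}$. So the restriction of $\mathcal G$ to pairs that are not close has norm at most $3|\Omega|^2|\mathcal F|\sqrt{A\eta}=1/2$. Hence $\langle\mathcal G,\one_{\mathrm{close}}\rangle\ge1/2$. The Cauchy--Schwarz inequality gives $\|\one_{\mathrm{close}}\|^2\ge1/(4A^2)$, which contradicts \eqref{eq:sparse}. The claim follows.

For fixed $\omega$ and $f$, the functions $y^v_{\omega,f}$ lie in a known space of dimension $\Xi^{O(1)}$. From their covariance matrix we can evaluate the left side of \eqref{eq:violation} for all $v_0$, to within $1/N$, in time $N\Xi^{O(1)}$. We choose $\omega,f,v_0$ for which it is at least $\eta^2/2$. We round $y^{v_0}_{\omega,f}$ to a function $\chi$ with $O(\log N)$-bit values, and append $\chi$ to $\mathcal H$. Then $\|\chi\|^2\le2A$ and $\E_v\langle y^v_{\omega,f},\chi\rangle^2\ge\eta^2/4$.

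The new feasible space lies inside the old one. Its distance from $\phi^v$ is at least $|\langle y^v_{\omega,f},\chi\rangle|/\|\chi\|$, a number that is at most $\sqrt A$ for $v\in V'$. By Pythagoras' theorem, $\sum_{v\in V}\min(Q_v,2A)$ increases by at least $|V'|\eta^2/(8A)$. This sum never exceeds $2AN'$. So after $O(A^3/\eta^2)=\Xi^{O(1)}$ repetitions, at most $N'/A$ strings are unsettled. We list all pairs that contain one of them.

\medskip\noindent{\bf Step 2. A settled $v$ yields a filter.}
Suppose $\ed(u,v)\le r$. Choose options from the root down so that all labels are true. Let $\phi_\omega=N'\one_{\{u\}}$ for the transcripts that follow these choices, and $\phi_\omega=0$ for the others. This system is feasible for $v$, whatever $\mathcal H$ is. So $Q_v<\infty$. As $\phi^v$ is the point of least norm, its inner product with $\phi$ is $Q_v$. That is, the values $\phi^v_\omega(u)$ over the chosen transcripts sum to $Q_v$.

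For settled $v$ with $Q_v<\infty$, define
\[
\Theta(u,v)=\frac{\Xi}{Q_v^2}\sum_\omega\phi^v_\omega(u)^2 .
\]
By the Cauchy--Schwarz inequality, $\Theta(u,v)\ge1$ whenever $\ed(u,v)\le r$. On the other hand, $\Theta\ge0$ and $\sum_u\Theta(u,v)=\Xi N'/Q_v\le\Xi N'/A$.

\medskip\noindent{\bf Step 3. Listing the large entries.}
In an orthonormal basis of $\mathcal W$, the number $\Theta(u,v)$ is a quadratic form, depending on $v$, evaluated at the values of the basis functions at $u$. It is therefore the inner product of a vector that depends on $u$ and a vector that depends on $v$, in dimension $\Xi^{O(1)}\le N^{0.1}$. The coordinates are polynomially bounded, so they can be rounded to $O(\log N)$ bits with error at most $1/N$ in $\Theta$.

Split $U$ and the relevant strings of $V$ into groups of size $\lceil\Xi^{10}\rceil$, and add up the vectors within each group. One rectangular matrix product then gives the sum of $\Theta$ over every pair of groups. Coppersmith~\cite{Cop} showed that an $a\times a^{0.17}$ matrix and an $a^{0.17}\times a$ matrix can be multiplied with $a^{2+o(1)}$ operations. So this takes time $(N'/\Xi^{10})^{2+o(1)}=O(N^2\Xi^{-17})$.

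Only $O(\Xi N'^2/A)$ of the computed sums are at least $1/2$. We list all pairs in those pairs of groups. Their number is $O(\Xi^{21}N'^2/A)=O(N^2\Xi^{-17})$, and they include every pair with $\Theta\ge1$.\qed

\section{Proofs of Theorems~\ref{thm:gap} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $W=\lceil n^{1/5}\rceil$ and $N=2W$. Choose $C$ and $\epsilon_0$ so that $s^{12}\le m$ and $2m\le N^\delta$. Let $\alpha_0\ge2$ be a power of two that bounds the factor in Theorem~\ref{thm:batch} for strings of length $2m$. We can take $\alpha_0=O(\ell\log m/L)$.

\emph{The outer layer.} Cut $x$ into $M^d=O(Mn/W)$ blocks of length at most $W$. Run $\SAMPLE$ with threshold $k$ and an oracle of quality $32\alpha_0$, described next. The resulting quality is $1024\alpha_0$.

\emph{The inner layer.} Consider a query that compares a block $x_I$ with a window $y_J$ at threshold $a\ge1/(64\alpha_0)$. If their lengths differ by more than $a$, reject. Otherwise, if $a\ge|x_I|$, accept, since the distance is at most $2a$. In the remaining case $a<W$ and $|y_J|\le2W$.

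Let $W'=mM^{d'}$ be the least number of this form that is at least $4W$. Cover the extended string $y$ by \emph{frames} of length $W'$ that start at the multiples of $W'/2$. Cut each frame into $M^{d'}$ blocks of length $m$. Some frame contains $J$, and its blocks cut $y_J$ into $M^{d'}$ possibly empty pieces. We answer the query by running $\SAMPLE$ on the pair $(y_J,x_I)$, with this partition, threshold $a$, and an oracle of quality $\alpha_0$. All inner runs use the same coins, which are independent of the outer coins. We write $Z$ and $Z'$ for the numbers of Theorem~\ref{thm:sample} in the outer and inner layers.

\emph{The inner oracle.} An inner query compares a piece $v$ of a block of $y$ with a window $u$ of $x_I$, at a threshold $a'$. The two easy cases are handled as before. In the remaining case $a'<m$ and $|u|\le2m$. Pad $x_I$ with $2m$ copies of its extension symbol on each side, and let $X_I$ be the list of its at most $N$ substrings of length $2m$. Then $u$ is a substring of a member of $X_I$. We accept if $\Est_{X_I}(u,v)\le\alpha_0a'$.

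The functions $\Est_{X_I}$ use their own coins. So in each layer the oracle's answers are independent of that layer's coins, as Theorem~\ref{thm:sample} requires. A union bound over the $O(n^3L)$ possible outer queries shows that all of them are answered correctly with probability $1-o(1)$.

\emph{Preparing the batches.} Suppose a pair $(I,a)$ occurs for the first time in an outer query that needs an inner run. By part 3 of Theorem~\ref{thm:sample}, only frames within distance $O(L^3k)$ of $I$ are relevant. Moreover, the inner run needs $\Est_{X_I}$ on a block only if $a/Z'\le a'<m$ for that block. We collect all blocks of the relevant frames that have $Z'>a/m$. By Markov's inequality their expected number is
\[
O(L^3k/m)\cdot sm/a=O(L^3sk/a).
\]
We split them into lists of at most $N$ blocks and apply Theorem~\ref{thm:batch} to $X_I$ and each list. Since $k/a\ge\sqrt n/W\ge N$, this takes expected time $O(L^3s(k/a)N^{1-\delta})$.

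\emph{Running time.} For a block $I$, only powers of two $a\ge k/Z_I$ occur, so the values $k/a$ sum to at most $2Z_I$. The expected time for all batches is therefore
\[
O\bigl((Mn/W)\cdot L^3s^2N^{1-\delta}\bigr)=O(s^3n/m).
\]
The outer layer takes $O(s^2Mn/W)$ expected steps. Each query among them costs $O(s^2MW/m)$ expected inner steps, of time $O(\log n)$ each. The coins of the two layers are independent. So, outside the failure events of Theorems~\ref{thm:sample} and~\ref{thm:batch}, the running time is bounded by a random variable with mean $O(s^5n/m)$.

Stop the algorithm after a large constant times this bound. It is then correct with probability at least $2/3$. The majority of $O(\log n)$ independent runs has error probability at most $n^{-2}$, and takes time $O(s^6n/m)=O(n/\sqrt m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First run the exact algorithm of~\cite{LV,LMS} with distance bound $\sqrt n$. With linear-time suffix sorting for integer alphabets~\cite{KSB}, this takes time $O(n)$. If it finds the distance, output it.

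Otherwise apply Theorem~\ref{thm:gap} with the smallest allowed $m$ to every power of two $k\in[\sqrt n,2n]$. The quality is $Q=O(\log\ell)=O(\log\log\log n)$, and the total time is $O(n\log n/\sqrt m)=o(n)$. Output $Qk$ for the smallest accepted $k$. With probability at least $1-1/n$, all the answers are correct. Then $\ed(x,y)\le Qk$ because $k$ was accepted. Also $k\le2\,\ed(x,y)$, because the least power of two that is at least $\ed(x,y)$ is accepted.
\end{proof}

The factor $\log\log\log n$ has a single source. $\SAMPLE$ spends a factor $\ell^{O(1)}$ on each of the $O(L/\ell)$ levels of its tree. If this could be reduced to a constant per level, the same argument would give a constant-factor approximation in linear time.

\begin{thebibliography}{99}

\bibitem{ACW} J.~Alman, T.~M. Chan and R.~Williams. Polynomial representations of threshold functions and algorithmic applications. In \emph{FOCS}, 2016.

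\bibitem{AKO} A.~Andoni, R.~Krauthgamer and K.~Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. In \emph{FOCS}, 2010.

\bibitem{AN10} A.~Andoni and H.~L. Nguyen. Near-optimal sublinear time algorithms for Ulam distance. In \emph{SODA}, 2010.

\bibitem{AN20} A.~Andoni and N.~S. Nosatzki. Edit distance in near-linear time: it's a constant factor. In \emph{FOCS}, 2020.

\bibitem{AO} A.~Andoni and K.~Onak. Approximating edit distance in near-linear time. In \emph{STOC}, 2009.

\bibitem{BI} A.~Backurs and P.~Indyk. Edit distance cannot be computed in strongly subquadratic time (unless SETH is false). In \emph{STOC}, 2015.

\bibitem{BES} T.~Batu, F.~Erg\"un and C.~Sahinalp. Oblivious string embeddings and edit distance approximations. In \emph{SODA}, 2006.

\bibitem{BEGHS} M.~Boroujeni, S.~Ehsani, M.~Ghodsi, M.~Hajiaghayi and S.~Seddighin. Approximating edit distance in truly subquadratic time: quantum and MapReduce. In \emph{SODA}, 2018.

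\bibitem{BR} J.~Brakensiek and A.~Rubinstein. Constant-factor approximation of near-linear edit distance in near-linear time. In \emph{STOC}, 2020.

\bibitem{CDGKS} D.~Chakraborty, D.~Das, E.~Goldenberg, M.~Kouck\'y and M.~Saks. Approximating edit distance within constant factor in truly sub-quadratic time. In \emph{FOCS}, 2018.

\bibitem{Cop} D.~Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.}, 11(3):467--471, 1982.

\bibitem{Gor} E.~Gorbachev. Factor three approximation for edit distance. arXiv:2610.01311, 2026.

\bibitem{KSB} J.~K\"arkk\"ainen, P.~Sanders and S.~Burkhardt. Linear work suffix array construction. \emph{J. ACM}, 53(6):918--936, 2006.

\bibitem{KS} M.~Kouck\'y and M.~Saks. Constant factor approximations to edit distance on far input pairs in nearly linear time. In \emph{STOC}, 2020. arXiv:1904.05459.

\bibitem{LMS} G.~M. Landau, E.~W. Myers and J.~P. Schmidt. Incremental string comparison. \emph{SIAM J. Comput.}, 27(2):557--582, 1998.

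\bibitem{LV} G.~M. Landau and U.~Vishkin. Fast string matching with $k$ differences. \emph{J. Comput. Syst. Sci.}, 37(1):63--78, 1988.

\bibitem{MR} X.~Mao and A.~Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.

\bibitem{OAI} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, \url{github.com/openai/math}, 2026.

\bibitem{RS} A.~Rakhlin and K.~Sridharan. Online learning with predictable sequences. In \emph{COLT}, 2013.

\bibitem{Val} G.~Valiant. Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. \emph{J. ACM}, 62(2), 2015.

\end{thebibliography}

\end{document}
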